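\documentclass[leqno,11pt]{amsart}
\usepackage{latexsym,amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\C}{{\mathbb C}}\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\A}{\mathcal{A}}\newcommand{\T}{\mathcal{T}}
\newcommand{\OO}{\mathcal{O}}\newcommand{\RR}{\mathcal{R}}
\newcommand{\VV}{\mathcal{V}}\newcommand{\MM}{\mathcal{M}}
\newcommand{\DD}{\mathcal{D}}\newcommand{\YY}{\mathcal{Y}}
\newcommand{\Mir}{\mathsf{M}}\newcommand{\hh}{\mathsf{h}}
\newcommand{\tb}{\tau_{\mathrm{BCOV}}}
\newcommand{\tr}{\operatorname{tr}}\newcommand{\Det}{\operatorname{Det}}
\newcommand{\Res}{\operatorname{Res}}\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\ord}{\operatorname{ord}}\newcommand{\Hess}{\operatorname{Hess}}
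\newcommand{\vir}{\mathrm{vir}}\newcommand{\pol}{\mathrm{pol}}
\newcommand{\lr}[2]{\langle#1,#2\rangle}

\title[Genus one mirror symmetry for Batyrev threefolds]{Contracted
curves and the genus one mirror conjecture for Batyrev threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

The conjecture of Batyrev and Materov \cite{BM}, proved by Szenes and
Vergne \cite{SV} and by Borisov \cite{Bor}, concerns maps from a fixed
rational curve. It expresses intersection numbers on the moduli spaces of
Morrison and Plesser \cite{MP} as sums over the critical points of a
Laurent polynomial. The next prediction of mirror symmetry, due to
Bershadsky, Cecotti, Ooguri and Vafa \cite{BCOV}, concerns curves of genus
one whose complex structure varies. It says that their numbers on a
Calabi--Yau threefold are determined by the spectra of the Laplace
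operators on the mirror. In this paper we prove this prediction for every
pair of threefolds given by Batyrev's construction \cite{Bat}.

Here is the setting. Let $\nabla$ and $\Delta$ be dual reflexive polytopes
of dimension four; there are $473{,}800{,}776$ choices for $\nabla$
\cite{KS}. After choosing triangulations one obtains a smooth Calabi--Yau
threefold $X$ with Newton polytope $\Delta$, and a mirror family of smooth
Calabi--Yau threefolds $Y_a$. The latter compactify the zero sets of the
Laurent polynomials $g=\sum a_\rho x^\rho$, where $\rho$ runs over the set
$\A$ of lattice points of $\nabla$.

On the $A$-side we have the genus one Gromov--Witten invariants $N_\beta$
of $X$ and their generating series
\[
 F_1(t)=-\frac1{24}\int_Xc_2(X)\,t+\sum_{\beta\ne0}N_\beta\,q^\beta .
\]
On the $B$-side we have the positive number $\tb(Y_a)$. It is a product of
holomorphic analytic torsions, normalized by Fang, Lu and Yoshikawa
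\cite{FLY} so as to depend only on the complex structure. The {\em BCOV
conjecture} states that, under the mirror map $t=t(a)$,
\begin{equation}\label{intro}
 \tb(Y_a)=C\,\bigl|e^{-F_1(t)}\bigr|^4\,
 \|\eta_0\|^{6+\chi(Y)/6}\,\|\eta_1\|^2 ,
\end{equation}
where $\eta_0$ and $\eta_1$ are the generators of $H^{3,0}(Y_a)$ and
$\det H^{2,1}(Y_a)$ normalized by their periods at the large radius limit.

For the quintic, \eqref{intro} follows from the computation of $\tb$ in
\cite{FLY} and the computation of $F_1$ by Zinger \cite{Zi}. Eriksson,
Freixas i Montplet and Mourougane \cite{EFM2} extended it to hypersurfaces
in projective spaces of any dimension, and Eriksson and Pochekai \cite{EP}
to the intersection of two cubics. On the $A$-side, Popa \cite{Po} and Kim
and Lho \cite{KL} treated complete intersections in projective space, and
Lho \cite{Lho} treated some hypersurfaces with two K\"ahler parameters.

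In these cases the threefold is cut out by ample divisors. This fails for
almost all Batyrev threefolds: $X$ contains curves on which the
anticanonical bundle of the ambient space has degree zero, and for such
curves the hyperplane principle is false in genus one. Correspondingly, the
discriminant of the mirror family has components attached to the faces of
$\nabla$. Physicists have determined their contributions to $F_1$ example
by example, by fitting exponents to known invariants \cite{CDFKM,HKTY}.

Our main result, Theorem \ref{main}, is that \eqref{intro} holds for all
reflexive polytopes and all triangulations. We prove it by computing both
sides. In particular, we obtain the closed formula
\begin{equation}\label{introformula}
 e^{-2F_1}=c\;\Pi^{\,|\A|-2-\chi(X)/12}\,
 \det\Bigl(\frac{\partial t}{\partial a}\Bigr)
 \prod_{G}E_G^{(-1)^{\dim G}v_G/6}
 \prod_{G\ne\nabla}J_G^{(-1)^{\dim G}l_G}.
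\end{equation}
The products run over the faces $G$ of $\nabla$. Here $\Pi$ is the
fundamental period, $E_G$ is the principal determinant of $G$, $J_G$ is the
Jacobian of a local mirror map, and $v_G$ and $l_G$ are the volume and the
number of interior lattice points of the dual face. We now describe the
proof and the layout of the paper.

The notation is fixed in \S\ref{sec:prelim}. In \S\ref{sec:toric} we study
the toric Calabi--Yau variety of an arbitrary lattice polytope, and
differentiate its genus one potential with respect to the coefficient of an
interior lattice point. Givental's formula gives this derivative as a sum
over the same critical points that appear in the toric residue. We write
the sum as a trace on a graded Jacobian ring. The trace telescopes to a
product of determinants (Proposition \ref{pencil}).

In \S\ref{sec:quasi} we pass to the genus one analogues of the
Morrison--Plesser spaces, the moduli spaces of quasimaps. As in \cite{KL},
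their merit is that the domain curves have no rational tails. Serre duality
then compares $X$ with the canonical bundle of the ambient space, for every
curve class of positive anticanonical degree.

The remaining curves are the subject of \S\ref{sec:contracted}. They live
on toric threefolds attached to the two-dimensional faces of $\nabla$. We
place such a face in the interior of a larger polygon, where all of its
lattice points fall within the scope of \S\ref{sec:toric}. Curves which
move from one face to another are handled by flops.

In \S\ref{sec:bcov} we compute $\tb(Y_a)$ from the asymptotic formula of
\cite{EFM1} and a stringy Libgober--Wood identity. The two computations are
matched in \S\ref{sec:proof}.

We close with a remark on scope. We impose no condition on the polytope. In
particular, $X$ may have non-toric divisors and $Y_a$ may have
non-polynomial deformations; both contribute to \eqref{intro}. However, the
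identity is proved only on Batyrev's family $Y_a$ itself, so $N_\beta$ is a
sum over all curve classes with given degrees on the toric divisors. When
all divisors of $X$ are toric, this is the whole moduli space. We do not
determine the constant $C$.

\section{Preliminaries: Batyrev pairs and their periods}\label{sec:prelim}

We refer to \cite{Bat,CK,GKZ} for the standard facts recalled here.

\subsection{Polytopes and threefolds}
Let $N$ be a lattice of rank four with dual $M$, and let
$\nabla\subset N_\R$ and $\Delta\subset M_\R$ be dual reflexive polytopes.
Put $\A=\nabla\cap N$. For a lattice polytope $G$ we write $G^\circ$ for
the set of lattice points in its relative interior; thus $G^\circ=G$ if $G$
is a point. A proper face $G$ of $\nabla$ has a dual face
$G^*\subset\Delta$ of dimension $3-\dim G$. We put
\[
 v_G=\Vol(G^*),\qquad l_G=|(G^*)^\circ|,\qquad v_\nabla=1 .
\]
Volumes are normalized so that a unimodular simplex has volume one.

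Fix a regular triangulation $\T$ of $\nabla$ with vertex set $\A$, all of
whose maximal simplices contain the origin. It defines a toric orbifold $P$
with invariant divisors $D_\rho$, $\rho\ne0$. Put $L=-K_P$ and $D_0=-L$.
Since empty lattice triangles are unimodular, the orbifold points of $P$
are isolated. The bundle $L$ is globally generated, and a general member
$X\in|L|$ is a smooth Calabi--Yau threefold.

Let $\sigma\subset\partial\nabla$ be a simplex of $\T$, and let $G$ be the
smallest face containing it. The torus orbit of $\sigma$ meets $X$ in the
product of a torus of dimension $\dim G-\dim\sigma$ and a nondegenerate
hypersurface with Newton polytope $G^*$. This is empty when $G$ is a facet,
so $X$ depends only on the triangulations of the two-dimensional faces.

In the same way, a triangulation of $\Delta$ defines a toric variety
$\check P$. The closure $Y_a\subset\check P$ of the zero set of
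$g=\sum_{\rho\in\A}a_\rho x^\rho$ is a smooth Calabi--Yau threefold when
$g$ is nondegenerate, and $\chi(Y_a)=-\chi(X)$. We often write $Y$ for
$Y_a$.

\subsection{Principal determinants}
Let $G$ be any lattice polytope, of dimension $d$. Put
$g_G=\sum_{\rho\in G}a_\rho x^\rho$, summed over the lattice points, and
let $E_G(a)$ be its principal determinant \cite[Ch.~10]{GKZ}. If the
lattice points of $G$ generate a proper sublattice of their affine span, we
raise the determinant of \cite{GKZ} to the power given by the index. The
polynomial $E_G$ vanishes exactly when $g_G$ is degenerate. We need three
of its properties, with equalities understood up to nonzero constants.

\begin{enumerate}
\item[(E1)] If a height function defines a subdivision of $G$ whose maximal
cells $G_i$ are marked by all their lattice points, then the initial form
of $E_G$ is $\prod E_{G_i}$. For a point, $E_\rho=a_\rho$. For a segment
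$e=[\rho,\rho']$, $E_e=a_\rho a_{\rho'}\delta_e$, where $\delta_e$ is the
ordinary discriminant. For a pyramid of height one with base $G'$ and apex
$\rho$, $E_G=a_\rho^{\Vol(G')}E_{G'}$.
\item[(E2)] At a general point of a component of $\{E_G=0\}$, the Euler
characteristic of the hypersurface $\{g_G=0\}\subset(\C^*)^d$ exceeds its
generic value by $(-1)^d\ord E_G$; see \cite{Est}.
\item[(E3)] If $\rho\in G^\circ$, then up to a factor independent of
$a_\rho$ we have $E_G=\prod_i(a_\rho+w_i)$. Here the $w_i$ are the values
of $x^{-\rho}g_G-a_\rho$ at its $\Vol(G)$ critical points.
\end{enumerate}

\subsection{Mirror maps}
Fix a regular triangulation of $G$ in which every lattice point is a
vertex. The cones over its simplices define a toric Calabi--Yau orbifold
$Z_G$ of dimension $d+1$, with divisors $D_\rho$. For $G=\nabla$ it is the
total space of $K_P$. We record the class of a curve by the vector
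$\beta=(\beta_\rho)$ of its degrees on the $D_\rho$. It lies in
\[
 \Lambda_G=\Bigl\{\beta\in\Z^{G\cap N};\ \sum\beta_\rho=0,\
 \sum\beta_\rho\,\rho=0\Bigr\}.
\]
The {\em large radius region} is the region where the monomials
$a^\beta=\prod a_\rho^{\beta_\rho}$ are small for all nonzero effective
$\beta$. We work on a simply connected open part of it.

In this region each monomial $a_\rho x^\rho$ dominates the others on some
compact torus $T_\rho$. The {\em local mirror map} and its Jacobian are
\begin{equation}\label{local}
 s_\rho=\frac1{(2\pi i)^d}\int_{T_\rho}\log(x^{-\rho}g_G)\,\frac{dx}x,
 \qquad
 J_G=\det\Bigl(\frac{\partial s_\rho}{\partial a_{\rho'}}\Bigr)
 _{\rho,\rho'\in G^\circ}.
\end{equation}
The function $s_\rho$ is $\log a_\rho$ plus a power series in the
$a^\beta$. It involves only the coefficients on the smallest face
containing $\rho$. Hence the full matrix $\partial s/\partial a$ is block
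triangular, and its determinant is the product of the $J_{G'}$ over all
faces $G'$ of $G$. For a point and for a segment we have
\begin{equation}\label{small}
 J_\rho=a_\rho^{-1},\qquad J_e=\pm\delta_e^{-1/2}.
\end{equation}
Indeed, on a segment each $e^{s_\rho}$ is the leading coefficient times a
product of roots, up to sign, so $1/J_e$ is a Vandermonde determinant.

The $I$-function of $Z_G$ has the form
$1+z^{-1}\sum s_\rho D_\rho+O(z^{-2})$. The twisted sectors do not enter
the term in $z^{-1}$, since they have age at least two.

Now take $G=\nabla$, and define $\Pi$ and $t_\rho$, $\rho\in\A$, by
\begin{multline}\label{frob}
 \frac1{a_0}\sum_{\beta}(-1)^{\beta_0}a^{\beta+\epsilon}\,
 \frac{\Gamma(1-\beta_0-\epsilon_0)}{\Gamma(1-\epsilon_0)}
 \prod_{\rho\ne0}\frac{\Gamma(1+\epsilon_\rho)}
 {\Gamma(1+\beta_\rho+\epsilon_\rho)}\\
 =\Pi\cdot\Bigl(1+\sum_\rho t_\rho\epsilon_\rho+O(\epsilon^2)\Bigr),
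\end{multline}
where $\beta$ runs over the effective classes in $\Lambda_\nabla$. Then
$\Pi=J_\nabla$ is the fundamental period of $Y_a$, and $t$ is the mirror
map of $X$. For $\beta\in\Lambda_\nabla$ put
$t_\beta=\sum\beta_\rho t_\rho$. The functions $\Pi$ and $\Pi t_\beta$
solve the hypergeometric system of \cite{GKZ}. Differentiating the
$I$-function of $Z_\nabla$ term by term gives
\begin{equation}\label{dI}
 z\,\partial_{a_0}I=\Pi\,D_0\Bigl(1+z^{-1}\sum t_\rho D_\rho
 +O(z^{-2})\Bigr).
\end{equation}

\subsection{The two sides}\label{sec:sides}
For $\beta\in\Lambda_\nabla$ let $N_\beta$ be the sum of the genus one
Gromov--Witten invariants of $X$ over the curve classes with degrees
$\beta$. Put $q^\beta=(-1)^{\beta_0}e^{t_\beta}$ and
\[
 F_1=-\frac1{24}\sum_{\rho\in\A}t_\rho\int_Xc_2(X)D_\rho
 +\sum_{\beta\neq0}N_\beta\,q^\beta .
\]

On $Y_a$ we have the forms $\Xi=\Res\frac1g\frac{dx}x$ and
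$\eta_0=\Xi/\Pi$. As we recall in \S\ref{sec:bcov}, there is an exact
sequence
\begin{equation}\label{h21}
 0\to H^{2,1}_\pol\to H^{2,1}(Y_a)\to
 \bigoplus_{\dim G=2}H^{1,0}(C_G)^{\oplus l_G}\to0 .
\end{equation}
Here $C_G$ is the smooth projective curve defined by $g_G$, and
$H^{2,1}_\pol$ is spanned by the derivatives of $\eta_0$ with respect to
$a$, taken modulo $H^{3,0}$. Choose a basis of the lattice of those
$\beta\in\Lambda_\nabla$ which vanish at the interior points of the facets.
The corresponding $t_\beta$ are the flat coordinates, and the derivatives
of $\eta_0$ along them form a basis of $H^{2,1}_\pol$.

The forms $\omega_\rho=\Res\frac{x^\rho}{g_G}\frac{dx}x$,
$\rho\in G^\circ$, are a basis of $H^{1,0}(C_G)$. By \eqref{local}, the
matrix $\partial s_\rho/\partial a_{\rho'}$ is their matrix of periods over
the vanishing cycles of $C_G$. Multiplying by its inverse gives the
normalized differentials of $C_G$.

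We let $\eta_1\in\det H^{2,1}(Y_a)$ be the wedge product of the derivatives
of $\eta_0$ along the flat coordinates and of the normalized differentials.
Thus $\eta_0$ and $\eta_1$ are normalized by their periods at the large
radius limit, as in \cite{BCOV,FLY,EFM2}. All norms are Hodge norms.

Finally, let $\Theta(a)$ be the right hand side of \eqref{introformula}
without the constant $c$. The Jacobian there has size $|\A|$, and the first
product includes $G=\nabla$.

\begin{theorem}\label{main}
Let $(X,Y_a)$ be any Batyrev pair of Calabi--Yau threefolds. Then $F_1$
converges in the large radius region, and there are constants $c\ne0$ and
$C>0$ such that
\begin{enumerate}
\item $e^{-2F_1(t(a))}=c\,\Theta(a)$;
\item $\tb(Y_a)=C\,\bigl|e^{-F_1(t(a))}\bigr|^4\,
\|\eta_0\|^{6+\chi(Y)/6}\,\|\eta_1\|^2$.
\end{enumerate}
\end{theorem}

The proof is completed in \S\ref{sec:proof}. It combines Propositions
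\ref{positive}, \ref{polygon}, \ref{gluing} and \ref{B}.

\begin{remark}
1. For the quintic, each of the five vertex coefficients occurs in the
first product of $\Theta$ with exponent $(4-4+30-100+125)/6=55/6$. The
Jacobian and the factors $J_\rho^4$ lower this to $25/6$. We recover
Zinger's formula, with leading term $-\frac{25}{12}t$.

2. For the octic in $\mathbb P(1,1,2,2,2)$, the polytope $\nabla$ has one
edge $e$ of length two, with $v_e=16$ and $l_e=3$. The two products contain
$\delta_e$ with total exponent $(3-3+12-16)/6+3/2=5/6$. This is the
exponent found in \cite{CDFKM}.
\end{remark}

\section{Genus one invariants of toric Calabi--Yau varieties}
\label{sec:toric}

In this section $G$ is a triangulated lattice polytope of any dimension
$d$, and $Z=Z_G$. We choose a point of $G^\circ$ as the origin and write
\[
 g_G=a+W(x),\qquad a=a_0,\qquad \partial=\partial/\partial a,\qquad E=E_G.
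\]
The symbol $\sim$ denotes equality up to a factor independent of $a$. We
take the other coefficients general. Then $W$ is nondegenerate and its
critical points $x_i$ are nondegenerate, with critical values $w_i$ and
logarithmic Hessians $H_i$.

The chosen point defines an action of $\C^*$ on $Z$ with compact fixed
locus. Let $\lambda$ be the equivariant parameter, and let $H$ be the
equivariant orbifold cohomology of $Z$. Write $F_Z$ for the equivariant
genus one potential at $s=\sum s_\rho D_\rho$, including its linear term.

\subsection{The mirror}
Let $\C[K]$ be the graded ring spanned by the monomials $y^px^n$ with
$n\in pG$, and let $\theta_1,\dots,\theta_d$ be the logarithmic derivatives
in $x$. Put
\[
 \RR=\C[K]\big/(y\theta_1W,\dots,y\theta_dW),\qquad
 \MM=\C[K][z]\Big/\sum_j(z\theta_j+y\theta_jW)\,\C[K][z].
\]
The ring $\C[K]$ is Cohen--Macaulay, and $y,y\theta_1W,\dots,y\theta_dW$ is
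a regular sequence. Hence $\RR_p$ embeds in
$\VV_p=y^p\cdot\{\text{functions on the }x_i\}$, with equality for
$p\ge d$. Choose Laurent polynomials $\phi_j$ supported in $\nu_jG$,
independent of $a$, such that the elements $y^p\phi_j$ with $p\ge\nu_j$
form a basis of $\RR$. They also form a $\C[z]$-basis of $\MM$, so we
identify $\MM=\RR[z]$.

We use the following results. The first is the mirror theorem of
\cite{CCIT}. The other two are due to Givental \cite{Giv1,Giv2}; for
orbifolds see \cite{Zo} and \cite[Prop.~5.23]{Ir}.

\begin{enumerate}
\item[(M1)] There is a graded isomorphism
$\Mir=\Mir_0+z\Mir_1+\cdots:\MM\to H[z]$ with $\Mir(1)=1$. It carries
$z\partial_{a_\rho}+yx^\rho$ to the quantum connection
$z\partial_{a_\rho}+(\partial_{a_\rho}s)\star$. The map $\Mir_0$ is a ring
isomorphism onto quantum cohomology, and it sends $yg_G$ to $\lambda$. Up
to a constant, it matches the residue pairing with the Poincar\'e pairing.
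\item[(M2)] The canonical coordinates $u_i$ are the critical values of
$yg_G-\lambda\log y$, and the idempotents have inverse squared norms equal
to the Hessians $\Hess_i$, up to a constant. Let $S_i$ be the columns of
Givental's solution $\Psi(1+Rz+\cdots)e^{u/z}$. Then $\lr{\Mir\phi}{S_i}$
is the normalized stationary phase expansion of
\[
 \int e^{(yg_G-\lambda\log y)/z}\,\phi\,\frac{dy}y\frac{dx}x
\]
at the $i$th critical point.
\item[(M3)] $dF_Z=\frac1{48}\sum_id\log\Hess_i+\frac12\sum_iR_{ii}\,du_i$.
\end{enumerate}

In our situation the critical points are $(x_i,y_i)$, and
\begin{equation}\label{crit}
 y_i=\frac{\lambda}{a+w_i},\qquad \partial u_i=y_i,\qquad
 \Hess_i=\lambda y_i^dH_i,\qquad \sum_iy_i=\lambda\,\partial\log E .
\end{equation}
The last equality is (E3).

Let $b_p$ be the determinant of $\Mir_0:\RR_p\to H^{2p}$, in bases
independent of $a$. After inverting $\lambda$, the map $\Mir_0$ extends to
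$\VV_p$; let $\bar b_p$ be the determinant of the extension.

\begin{lemma}\label{bbar}
We have $\bar b_p\sim E^{d/2-p}$. In particular, $b_d\sim E^{-d/2}$.
\end{lemma}
\begin{proof}
Multiplication by $\lambda=y(a+W)$ from $\VV_p$ to $\VV_{p+1}$ has
determinant $\sim E$. Hence $\bar b_{p+1}E\sim\bar b_p$. By \eqref{crit},
the residue pairing between $\VV_p$ and $\VV_{d-p}$ does not depend on $a$,
and neither does the Poincar\'e pairing. Hence $\bar b_p\bar b_{d-p}\sim1$.
\end{proof}

\subsection{A trace formula}

\begin{prop}\label{pencil}
We have
\[
 \partial F_Z=-\frac{(d-1)(3d-2)}{48}\,\partial\log E
 -\frac12\sum_{p=1}^{d-1}\partial\log b_p .
\]
\end{prop}

\begin{proof}
Write the expansion in (M2) as
\[
 e^{u_i/z}\Hess_i^{-1/2}\bigl(\phi(x_i,y_i)+z\,\ell_i(\phi)+\cdots\bigr).
\]
On our basis elements, the $\ell_i$ assemble into a map
$\ell:\RR_p\to\VV_{p-1}$. Put $\mathsf B=\Mir_0^{-1}\Mir_1$. By (M2) we
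have $\ell=\mathsf B+\mathsf R$, where $\mathsf R$ is linear over
$\C[\lambda^{\pm1}]$ and has diagonal entries $R_{ii}$ in the basis of
idempotents. Compose with multiplication by $y$ and take traces on
$\RR_d=\VV_d$. This gives
\begin{equation}\label{traces}
 \sum_iR_{ii}\,\partial u_i
 =\tr(\ell y\,|\,\RR_d)-\tr(\mathsf By\,|\,\RR_d).
\end{equation}
We compute the two traces.

By (M1), $\Mir$ intertwines $z\partial+y$ with the quantum connection. The
coefficient of $z$ in this relation is
$\Mir_0^{-1}\partial\Mir_0=\mathsf By-y\mathsf B$. Since $y$ raises the
degree by one and $\mathsf B$ lowers it by one, we obtain
\[
 \partial\log b_p=\tr(\mathsf By\,|\,\RR_p)-\tr(\mathsf By\,|\,\RR_{p-1}).
\]
The sum over $p$ telescopes, and $b_0=1$. Therefore
\begin{equation}\label{telescope}
 \tr(\mathsf By\,|\,\RR_d)=\sum_{p=1}^d\partial\log b_p .
\end{equation}

To find $\ell$ we integrate first over $x$. With $\hbar=z/y$, and up to a
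constant,
\begin{equation}\label{xint}
 \int e^{W/\hbar}\phi_j\frac{dx}x
 =e^{w_i/\hbar}\hbar^{d/2}H_i^{-1/2}
 \bigl(\phi_j(x_i)+\hbar\,r_i(\phi_j)+\cdots\bigr).
\end{equation}
The integral over $y$ is then a Gamma integral. With $\nu=-\lambda/z$,
Stirling's formula reads
\[
 \Gamma(\nu+\alpha)=\sqrt{2\pi}\,\nu^{\nu+\alpha-1/2}e^{-\nu}
 \Bigl(1+\frac{\alpha^2-\alpha+1/6}{2\nu}+\cdots\Bigr).
\]
For the integrand $y^{d+1}\phi_j$ we have $\alpha=d/2+1$. Hence
\[
 \ell_i(y^{d+1}\phi_j)=y_i^d\Bigl(-\frac{d(d+2)/4+1/6}{2(a+w_i)}\,
 \phi_j(x_i)+r_i(\phi_j)\Bigr).
\]

We claim that the operator $r$ has trace zero. In $\MM$ we can write
\[
 y^{\nu_j+1}W\phi_j=\sum_{k,l}A^{(l)}_{kj}\,z^l\,y^{\nu_j+1-l}\phi_k,
\]
where $A^{(l)}_{kj}=0$ unless $\nu_k\le\nu_j+1-l$. In particular,
$A^{(2)}$ has zero diagonal. The operator $-\hbar^2\partial_\hbar$ acts on
the integrals \eqref{xint} by the matrix $\sum_lA^{(l)}\hbar^l$. Taking the
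logarithmic derivative of their determinant gives
$\tr r=-\tr A^{(2)}=0$, as claimed. Thus
\begin{equation}\label{trl}
 \tr(\ell y\,|\,\RR_d)=-\Bigl(\frac{d(d+2)}8+\frac1{12}\Bigr)
 \partial\log E .
\end{equation}

By \eqref{crit}, $\sum_i\partial\log\Hess_i=-d\,\partial\log E$. Substitute
this and \eqref{traces}, \eqref{telescope}, \eqref{trl} into (M3), and use
$b_d\sim E^{-d/2}$. The coefficient of $\partial\log E$ becomes
\[
 -\frac d{48}-\frac{d(d+2)}{16}-\frac1{24}+\frac d4
 =-\frac{(d-1)(3d-2)}{48}. \qedhere
\]
\end{proof}

\begin{cor}\label{twocases}
{\rm1.} If $G$ is a polygon, then
\[
 \partial F_Z=-\tfrac1{12}\,\partial\log E_G-\tfrac12\,\partial\log J_G .
\]
{\rm2.} If $G=\nabla$, then
\[
 \partial F_Z=-\tfrac18\,\partial\log E_\nabla-\tfrac12\,\partial\log
 \Bigl(\Pi^{|\A|-2}\det\frac{\partial t}{\partial a}\Bigr).
\]
\end{cor}

\begin{proof}
The spaces $\RR_1$ and $H^2$ are quotients of $\C^{G\cap N}$, by the
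vectors $\theta_jg_G$ and by the linear relations among the $D_\rho$
respectively. The map $\Mir_0$ is induced by the matrix
$\partial s/\partial a$, which sends the first set of vectors to the
second. So $b_1\sim\det(\partial s/\partial a)\sim J_G$. This proves the
first statement, and gives $b_1\sim\Pi$ in the second.

Let $G=\nabla$. Then $H=H^*_{\mathrm{orb}}(P)[\lambda]$, and the pairing is
$\int_P\gamma\gamma'/D_0$, where $D_0=\lambda-L$. By Poincar\'e duality on
$P$, the orthogonal complement of $H^{2p}$ in degree $2(4-p)$ is
$D_0H^{2(3-p)}$.

The $I$-function is the image of $1$ under a fundamental solution of the
quantum connection of the form $1+O(z^{-1})$. Apply $z\partial_{a_\rho}$ to
\eqref{dI} divided by $\Pi$, and let $z\to\infty$. We find
\[
 \Mir_0(y)=\Pi D_0,\qquad
 \Mir_0(y^2x^\rho)=\Pi D_0\sum_{\rho'}
 \frac{\partial t_{\rho'}}{\partial a_\rho}D_{\rho'} .
\]
So for $p=3$ and $p=2$, the map $\Mir_0$ takes $y\RR_{3-p}$ onto
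$D_0H^{2(3-p)}$. The determinants of these two maps are $\sim\Pi$ and
$\sim\Pi^{|\A|-4}\det(\partial t/\partial a)$. It follows that $y\RR_{3-p}$
is the orthogonal complement of $\RR_p$, and is therefore dual to
$\VV_p/\RR_p$. With Lemma \ref{bbar} this gives
\[
 b_3\sim E^{-1}\Pi,\qquad
 b_2\sim\Pi^{|\A|-4}\det\frac{\partial t}{\partial a}.
\]
Proposition \ref{pencil} now yields the second statement, since
$-\frac58+\frac12=-\frac18$.
\end{proof}

\section{The Morrison--Plesser spaces in genus one}\label{sec:quasi}

We return to the threefold $X\subset P$ and put $Z=Z_\nabla$. The three
spaces $X$, $P$ and $Z$ are quotients of affine varieties by the same
diagonalizable group. So we have the moduli spaces $Q(X,\beta)$,
$Q(P,\beta)$ and $Q(Z,\beta)$ of unmarked genus one quasimaps, stable for
the parameter $0^+$ \cite{CKM,CCK}. Write $\langle\,\cdot\,\rangle^X_\beta$
and $\langle\,\cdot\,\rangle^Z_\beta$ for integration against the virtual
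classes; for $Z$ it is equivariant. Let $\hh$ be the first Chern class of
the Hodge bundle $\mathbb E$, so that $\hh^2=0$.

\begin{lemma}\label{serre}
If $k=L\cdot\beta>0$, then
$(-1)^k\langle1\rangle^X_\beta=\langle1\rangle^Z_\beta
+\lambda^{-1}\langle\hh\rangle^Z_\beta$.
\end{lemma}

\begin{proof}
The domain curves have no rational tails, so they are elliptic curves or
cycles of rational curves. Hence the relative dualizing sheaf of the
universal curve $\pi$ is $\pi^*\mathbb E$. The bundle $L$ descends to the
coarse curves. It has nonnegative degree on every component and positive
total degree. Thus $H^0(L^{-1})=0$, and by duality $H^1(L)=0$.

Therefore $V=\pi_*L$ is a vector bundle of rank $k$ on $Q(P,\beta)$, and
$R^1\pi_*L^{-1}=(V\otimes\mathbb E)^\vee$. The virtual dimension of
$Q(P,\beta)$ is $k$. The space $Q(X,\beta)$ is the zero locus of a section
of $V$, so $\langle1\rangle^X_\beta=\int c_k(V)$. The space $Q(Z,\beta)$
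coincides with $Q(P,\beta)$, with the additional obstruction bundle
$(V\otimes\mathbb E)^\vee$ of weight $\lambda$. Expanding its Euler class
gives
\[
 \langle1\rangle^Z_\beta=(-1)^k\int\bigl(c_k(V)+\hh\,c_{k-1}(V)\bigr),
 \qquad
 \langle\hh\rangle^Z_\beta=(-1)^{k-1}\lambda\int\hh\,c_{k-1}(V).
\]
The lemma follows.
\end{proof}

To compare with stable maps we use the wall-crossing theorem of Zhou
\cite[\S1.11]{Zh}, conjectured by Ciocan-Fontanine and Kim. It says that
the quasimap classes are the Gromov--Witten classes with insertions
$[zI-z]_+$ at $z=-\psi$, where $I$ is the $I$-function without its
exponential prefactor. This is an identity of cycles. It holds for
orbifolds, is equivariant, and may be capped with $\hh$.

\begin{prop}\label{positive}
The derivative of $F_1(t(a))+\frac12\log\Theta(a)$ with respect to $a_0$ is
a constant multiple of $1/a_0$.
\end{prop}

\begin{proof}
Write $\equiv$ for equality modulo functions whose derivative with respect
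to $a_0$ is a constant multiple of $1/a_0$. Then the classes with
$\beta_0=-L\cdot\beta=0$ may be ignored in all sums of monomials $a^\beta$.

The $I$-function of $X$ is $a_0$ times the left side of \eqref{frob}, with
$\epsilon_\rho=D_\rho/z$. Its constant term in $z$ is $a_0\Pi$.
Wall-crossing and the divisor and dilaton equations give
\[
 \sum_\beta(-1)^{\beta_0}\langle1\rangle^X_\beta\,a^\beta
 \equiv F_1(t(a))-\frac{\chi(X)}{24}\log\Pi .
\]
For $Z$ the constant term of the $I$-function is $1$, so
$\sum\langle1\rangle^Z_\beta a^\beta\equiv F_Z$.

The same argument applies with $\hh$ inserted. On
$\overline{M}_{1,1}$ the class $\hh$ is $\frac1{12}$ of the boundary. By
the splitting axiom, the derivative of the resulting Gromov--Witten series
with respect to $a_0$ is $\frac1{24}$ of the trace of quantum
multiplication by $\partial_{a_0}s$. This trace is $\sum y_i$, so
\eqref{crit} gives
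\[
 \sum_\beta\langle\hh\rangle^Z_\beta\,a^\beta
 \equiv\frac\lambda{24}\log E_\nabla .
\]
Lemma \ref{serre} and Corollary \ref{twocases} now yield
\begin{align*}
 F_1&\equiv F_Z+\frac1{24}\log E_\nabla+\frac{\chi(X)}{24}\log\Pi\\
 &\equiv-\frac12\log\Bigl(E_\nabla^{1/6}\,\Pi^{|\A|-2-\chi(X)/12}
 \det\frac{\partial t}{\partial a}\Bigr).
\end{align*}
The other factors of $\Theta$ do not involve $a_0$.
\end{proof}

\section{Contracted curves}\label{sec:contracted}

It remains to count the curves of degree zero on $L$. In this section
$q^\beta$ stands for $\exp\sum\beta_\rho s_\rho$. Functions such as
$\log E_G$ and $\log J_G$ are sums of an affine linear form in the $s_\rho$
and a power series in the $q^\beta$ without constant term. We denote this
power series by square brackets, as in $[\log E_G]$.

\subsection{Polygons}

\begin{lemma}\label{cells}
Let $G\subset G'$ be lattice polytopes. There is a height function on the
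lattice points of $G'$, zero on $G$ and positive elsewhere, whose
subdivision has every lattice point outside $G$ as a vertex and has the
following property. Each two-dimensional cell not contained in $G$ is
either a unimodular triangle, or a triangle of height one whose base is an
edge of $G$.
\end{lemma}

Here a segment is regarded as its own edge.

\begin{proof}
Start with the squared Euclidean distance to $G$. A tangent hyperplane to
its graph at a point outside $G$ touches it over a translate of a face of
$G$, disjoint from $G$. Add a small multiple of $|x|^2$ at the lattice
points outside $G$. Then each of them becomes a vertex.

Now perturb the heights of these points generically. Each cell becomes the
join of a face of $G$, possibly empty, with a simplex spanned by points
outside $G$. It contains no further lattice points. In dimension two this
is the assertion.
\end{proof}

Let $G$ be a lattice polygon with a regular unimodular triangulation.
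Choose a polygon $G'$ containing $G$ in its interior. Subdivide it as in
Lemma \ref{cells}, and refine the subdivision by the given triangulation of
$G$. The result is a regular unimodular triangulation of $G'$.

The classes in $\Lambda_G$ cut out a face of the cone of curves of
$Z_{G'}$. Their moduli spaces are compact. Denote their genus one
invariants by $N^G_\beta$.

\begin{prop}\label{polygon}
We have
\[
 \sum_{0\ne\beta\in\Lambda_G}N^G_\beta\,q^\beta=
 \Bigl[-\frac1{12}\log E_G-\frac12\log J_G
 +\frac16\sum_{e}\log\delta_e\Bigr],
\]
where $e$ runs over the edges of $G$.
\end{prop}

\begin{proof}
Consider the classes $\beta\in\Lambda_{G'}$ with $\beta_\rho\ne0$ for some
interior point $\rho$ of $G'$. A connected curve of such a class meets the
compact divisor $D_\rho$. It therefore lies over the vertex of the affine
cone, and the moduli space is compact. So the invariant does not depend on
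the equivariant parameters. Let $\mathcal N$ be the generating series of
these invariants.

The functions $s_\rho$ for interior $\rho$, together with the $a_\rho$ for
boundary $\rho$, are coordinates. Apply Corollary \ref{twocases} to every
interior point of $G'$. It shows that
\[
 \mathcal N+\Bigl[\frac1{12}\log E_{G'}+\frac12\log J_{G'}\Bigr]
\]
involves only classes supported on the boundary of $G'$. Hence it vanishes
when we set $q^\beta=0$ for all $\beta\notin\Lambda_G$.

We follow each term under this specialization. The series $\mathcal N$
becomes the left hand side of the proposition. By (E1), $E_{G'}$ becomes
$E_G\prod_e\delta_e$ times a monomial. The functions $s_\rho$ become those
of $G$ for $\rho\in G$, and become $\log a_\rho$ for $\rho\notin G$. So
$J_{G'}$ becomes $J_G\prod_eJ_e$ times a monomial.

Both monomials involve only vertices of $G$ and points outside $G$. At
these points $\log a_\rho=s_\rho$, so the monomials disappear from the
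brackets. Now use \eqref{small} and $-\frac1{12}+\frac14=\frac16$.
\end{proof}

A formula of this shape was predicted by Klemm and Zaslow \cite{KZ}. The
remodeling theorem \cite{FLZ} expresses the same invariants through
topological recursion.

\subsection{Edges}
Let $e$ be a segment of length $k$, so that $S=Z_e$ is the minimal
resolution of the $A_{k-1}$ singularity. Let $\mathcal Z\to C$ be a bundle
with fibre $S$ over a smooth projective curve of genus $\mathsf g$. Assume
that its structure group is the torus of $S$ and that $K_{\mathcal Z}$ is
trivial. For $\beta\in\Lambda_e$, the genus one invariant of $\mathcal Z$
in the fibre class $\beta$ is
\begin{equation}\label{ruled}
 (2\mathsf g-2)\,n_\beta,
\end{equation}
where $n_\beta$ depends only on $k$ and $\beta$. Indeed, the virtual class
is the fibrewise reduced class capped with the Euler class of
$K_C\oplus(\mathbb E^\vee\otimes T_C)$; see the proof of Theorem~1 in
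\cite{MaP}. So $n_\beta$ is the reduced invariant of $S$ with $-\hh$
inserted.

Apply Proposition \ref{polygon} to a triangle of height one over $e$. The
curves lie in the open set of $Z_{G'}$ given by the two triangles adjacent
to $e$. This is a bundle of the above kind over $\mathbb P^1$. Since
$[\log E_G]=[\log\delta_e]$ and $J_G=1$, we obtain
\begin{equation}\label{nbeta}
 \sum_{0\ne\beta\in\Lambda_e}n_\beta\,q^\beta=-\frac1{24}[\log\delta_e].
\end{equation}

Now let $e$ be an edge of $\nabla$. Put $p_e=\sum_{G\supset e}v_G$, summed
over the two-dimensional faces. This is the perimeter of the polygon $e^*$.
Pick's formula gives
\begin{equation}\label{pick}
 v_e=2l_e-2+p_e .
\end{equation}

\begin{prop}\label{gluing}
Let $\beta\ne0$ and $\beta_0=0$. Then $N_\beta=0$ unless $\beta$ is
supported on a two-dimensional face $G$ of $\nabla$. If $\beta$ is
supported on $G$ but not on an edge, then $N_\beta=v_GN^G_\beta$. If
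$\beta$ is supported on an edge $e$, then
\begin{equation}\label{edge}
 N_\beta=\sum_{G\supset e}v_G\,N^G_\beta+(2l_e-2+2p_e)\,n_\beta ,
\end{equation}
where the sum runs over the two-dimensional faces.
\end{prop}

\begin{proof}
A connected curve of degree zero on $L$ lies in a fibre of the contraction
of $X$ defined by $L$. There are two kinds of nontrivial fibres. Each
two-dimensional face $G$ gives $v_G$ fibres, along which $X$ is \'etale
locally isomorphic to $Z_G$. Each edge $e$ gives a family of chains of
rational curves over an open curve, and their classes lie in $\Lambda_e$.
The first two statements follow.

For the third, we show first that \eqref{edge} does not depend on $\T$. The
height functions on $\partial\nabla$ for which every lattice point is a
vertex form a convex set. Along a general segment in it, the triangulations
of the two-dimensional faces change by exchanging the diagonals of one
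parallelogram at a time. Each exchange is a flop of $X$ and a flop of the
corresponding $Z_{G'}$. The flopped class is not proportional to any class
in $\Lambda_e$. So $N_\beta$ and $N^G_\beta$ do not change, by \cite{LR}
and \cite{KM}.

We may therefore take $\T$ to refine the subdivision of $\partial\nabla$
obtained from Lemma \ref{cells} for the pair $e\subset\nabla$. Then in each
two-dimensional face containing $e$, the unit segments of $e$ are joined to
a single apex. The coarser subdivision defines a contraction of $X$, and
the curves of class $\beta$ lie in its fibres.

The union $U$ of the toric charts of these triangles is an $S$-bundle over
a toric surface. The restriction to $e^*$ of the equation of $X$ defines a
smooth projective curve $C$ of genus $l_e$ in this surface. The curves of
class $\beta$ in $X$ are the fibre curves over $C$. A one-parameter
subgroup degenerates the equation of $X$ to its restriction to $e^*$. Near
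these curves, this is a smooth deformation of $X\cap U$ to $U|_C$, and the
moduli space stays compact. By \eqref{ruled},
$N_\beta=(2l_e-2)n_\beta$.

For the same triangulation, the curves of class $\beta$ in $Z_{G'}$ lie in
an $S$-bundle over $\mathbb P^1$. So $N^G_\beta=-2n_\beta$, and
\eqref{edge} follows.
\end{proof}

\section{A formula for the BCOV invariant}\label{sec:bcov}

\subsection{Degenerations}
Write $\Det(\mathcal F)=\bigotimes_i(\det H^i(\mathcal F))^{(-1)^i}$. For a
Calabi--Yau threefold $Y$ with $h^1(\OO_Y)=0$ put
\[
 \DD=\Det(\OO_Y)^{3}\otimes\Det(\Omega_Y)^{-1}
 =(H^{3,0})^{3}\otimes\det H^{2,1}\otimes\det H^{1,1}.
\]
We give the first two factors their Hodge norms. We give the last the norm
for which an integral generator has length one.

\begin{theorem}[\cite{FLY,EFM1}]\label{asym}
Let $\YY\to S$ be a flat projective morphism from a smooth fourfold to a
smooth curve, whose general fibre $Y$ is as above. Let $\sigma$ be a
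generator of the line bundle $\DD$ on $S$, formed with the sheaf of
K\"ahler differentials. Let $\Xi$ be a section of $K_{\YY/S}$ whose divisor
$B$ lies in the singular fibres. Then
\[
 h=\log\tb-\log\|\sigma\|^2-\frac{\chi(Y)}{12}\log\|\Xi\|^2
\]
is harmonic away from the singular fibres. Near a singular fibre $Y_0$,
with local parameter $\zeta$, we have $h=(\kappa+o(1))\log|\zeta|^2$, where
\[
 \kappa=\frac16\bigl(\chi(Y_0)-\chi(Y)\bigr)
 -\frac1{12}\int_{B\cap Y_0}c_3(T_\YY).
\]
\end{theorem}

\begin{remark}
In \cite[\S4]{EFM1} this is stated for the K\"ahler extension of
$\bigotimes_p\Det(\Omega^p)^{(-1)^pp}$. By Serre duality, that bundle is
$\DD^{-1}$ twisted by $5(\chi(Y_0)-\chi(Y))$ times the point. Their
coefficient $\frac{29}6$ is thus $5-\frac16$. The two terms of $\kappa$ are
the local terms of the Riemann--Roch formula
$\deg\DD=\int(\frac16c_4+\frac1{12}c_1c_3)$ for the relative tangent class.
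\end{remark}

To apply the theorem we need a smooth ambient space. The singular points of
$\check P$ correspond to empty tetrahedra in the facets $\rho^*$ of
$\Delta$, where $\rho$ is a vertex of $\nabla$. Choose a projective toric
resolution $\tilde P\to\check P$ which is an isomorphism away from these
points. A smooth $Y_a$ avoids them, so we may regard it as a hypersurface
in $\tilde P$.

For a vertex $\rho$, consider the locus in $\tilde P$ lying over the
corresponding fixed point of the toric variety of $\nabla$. Let $f_\rho$ be
the number of fixed points in it. Let $k_\rho$ be the number of exceptional
divisors of $\tilde P\to\check P$ in it, and let $B_\rho$ be the part of
the discrepancy divisor that they support.

\begin{lemma}\label{LW}
We have $12k_\rho=2(f_\rho-v_\rho)-\int_{B_\rho}c_3(\tilde P)$.
\end{lemma}

\begin{proof}
Let $V$ be either $\tilde P$, or the variety obtained from it by
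contracting these $k_\rho$ divisors again. An empty tetrahedron of volume
$r$ adds $(r-1)(uv)^2$ to the stringy $E$-function. So the stringy
Libgober--Wood identity \cite[Thm.~3.8]{Bat2}, in the toric form of
\cite{BS}, reads
\[
 12\cdot\#\{\text{rays}\}=2\,\chi_{\mathrm{str}}(V)
 +c_1(V)\cdot\sum(\text{invariant curves}).
\]
Under the contraction, the number of rays drops by $k_\rho$ and
$\chi_{\mathrm{str}}$ drops by $f_\rho-v_\rho$. By the projection formula,
the last term grows by $\int_{B_\rho}c_3(\tilde P)$. Subtract the two
identities.
\end{proof}

Let $D_m$ run over the invariant divisors of $\tilde P$, and put
$Y_m=Y\cap D_m$. In this section $L$ denotes the line bundle of $Y$ in
$\tilde P$. We have the exact sequences
\begin{gather}
 0\to\Omega_Y\to\Omega_Y(\log)\to\bigoplus_m\OO_{Y_m}\to0,\label{res}\\
 0\to L^{-1}|_Y\to N\otimes\OO_Y\to\Omega_Y(\log)\to0.\label{conormal}
\end{gather}
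Each of $\OO_Y$, $L^{-1}|_Y$ and $\OO_{Y_m}$ is the cone of multiplication
by $g$ between two sheaves on $\tilde P$ which do not depend on $a$. This
trivializes their determinants of cohomology over the whole space $\C^\A$.
We obtain a generator
\[
 \sigma=\Xi^3\otimes\sigma_{\log}\otimes\bigotimes_m\sigma_m
\]
of $\DD$, where $\sigma_{\log}$ generates $\Det(\Omega_Y(\log))^{-1}$ and
$\sigma_m$ generates $\Det(\OO_{Y_m})$.

\begin{lemma}\label{torsion}
There is a constant $C$ such that
\[
 \tb(Y_a)=C\,\Bigl|\prod_GE_G^{(-1)^{\dim G}v_G/6}
 \prod_{\rho}a_\rho^{k_\rho}\Bigr|^2\,\|\sigma\|^2\,\|\Xi\|^{\chi(Y)/6},
\]
where $\rho$ runs over the vertices of $\nabla$.
\end{lemma}

\begin{proof}
Restrict the family to a general affine line $S\subset\C^\A$. Since $L$ is
globally generated, the total space $\YY\subset\tilde P\times S$ is smooth.
The sequences \eqref{res} and \eqref{conormal} hold in the family, so
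$\sigma$ is a generator at every point of $S$.

The divisor of $\Xi$ is the union of the $B_\rho$, each lying in the fibre
over $a_\rho=0$. Near $B_\rho$ the projection $\YY\to\tilde P$ is an
isomorphism.

We compute the Euler characteristic of a fibre orbit by orbit. An orbit of
$\tilde P$ lies over the orbit of some face $G$. It contributes only if it
has dimension $\dim G$, and then its contribution is that of $\{g_G=0\}$.
There are $v_G$ such orbits when $\dim G>0$, because $G^*$ is then
triangulated unimodularly. There are $f_\rho$ of them for a vertex $\rho$.
By (E2),
\[
 \chi(Y_0)-\chi(Y)=\sum_G(-1)^{\dim G}v_G\ord E_G
 +\sum_\rho(f_\rho-v_\rho)\ord a_\rho .
\]
With Lemma \ref{LW}, we see that $\kappa$ is the order of the product in
the statement.

So the logarithm of the ratio of the two sides extends to a harmonic
function on $S$. All factors are homogeneous in $a$, so this function grows
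at most logarithmically. Hence it is constant. Any two general points lie
on such a line, and the lemma follows.
\end{proof}

\subsection{The normalized frames}

\begin{prop}\label{B}
We have
$\tb(Y_a)=C\,|\Theta(a)|^2\,\|\eta_0\|^{6+\chi(Y)/6}\,\|\eta_1\|^2$.
\end{prop}

\begin{proof}
We express $\sigma$ through $\eta_0$ and $\eta_1$, ignoring constant
factors.

The bundle $L$ is nef and big on $Y$. So \eqref{conormal} shows that
$H^0(\Omega_Y(\log))=N_\C$, that $H^1$ and $H^3$ vanish, and that the dual
of $H^2$ is
\[
 T=\C^\A/\langle g,\theta_1g,\dots,\theta_4g\rangle .
\]
The section $\sigma_{\log}$ is the generator of $\det T$ induced by the
standard volume form on $\C^\A$.

Suppose that $D_m$ lies over the face $G$. Then $Y_m$ has the same coherent
cohomology as the projective hypersurface defined by $g_G$. The forms
$\omega_\rho=\Res\frac{x^\rho}{g_G}\frac{dx}x$ for $\rho\in G^\circ$ give
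\begin{equation}\label{sigmam}
 \sigma_m=\Bigl(\bigwedge_{\rho\in G^\circ}\omega_\rho\Bigr)^{(-1)^{\dim G}}.
\end{equation}
There are $l_G$ such divisors when $\dim G>0$, and $l_\rho+k_\rho$ for a
vertex $\rho$. The cohomology sequence of \eqref{res} splits into
\begin{gather}
 0\to N_\C\to\bigoplus_mH^0(\OO_{Y_m})\to H^{1,1}\to0,\label{first}\\
 0\to\bigoplus_{\dim G=3}H^{2,0}(Y_{G^*})\to T\to H^{2,1}\to
 \bigoplus_{\dim G=2}H^{1,0}(C_G)^{\oplus l_G}\to0.\label{second}
\end{gather}
In \eqref{second} we have dualized. Its middle map is
$v\mapsto\nabla_v\Xi=\Pi\,\nabla_v\eta_0$ modulo $H^{3,0}$. This proves
\eqref{h21}.

Let $\dim G\le2$. We claim that $\sigma_m$ is $J_G^{(-1)^{\dim G}}$ times
the normalized generator. For a vertex, $Y_m$ is empty, and the
trivialization comes from multiplication by $a_\rho$ on $\C$. So
$\sigma_m=a_\rho^{-1}=J_\rho$. For an edge, the normalized generator is
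given by the components of $Y_m$, which correspond to the roots of $g_G$.
The $\omega_\rho$ pair with them by residues, and by \eqref{local} the
determinant of this pairing is $\pm J_G$. For a two-dimensional face, the
claim is the definition of the normalized differentials. Since
\eqref{first} is defined over $\mathbb Q$, the components of the $Y_m$ give
a rational generator of $\det H^{1,1}$.

Now let $G$ be a facet, given by $\lr m{\cdot}=-1$, and let
$\rho\in G^\circ$. Consider the vector field $x^\rho\theta_m$, which is a
Demazure root of the ambient space. Its contraction with $\Xi$ restricts to
$\pm\omega_\rho$ on $Y_m$. So the first map of \eqref{second} sends
$\omega_\rho$, up to sign, to the corresponding variation of $g$:
\[
 \xi_\rho=\sum_{\rho'\notin G}(\lr m{\rho'}+1)\,a_{\rho'}\,
 \partial_{a_{\rho+\rho'}} .
\]
Let $\varpi$ be any solution of the hypergeometric system. It satisfies
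\[
 \partial_{a_0}\partial_{a_{\rho+\rho'}}\varpi
 =\partial_{a_\rho}\partial_{a_{\rho'}}\varpi,\qquad
 \sum_{\rho'}(\lr m{\rho'}+1)\,a_{\rho'}\partial_{a_{\rho'}}\varpi=-\varpi.
\]
Since $\lr m\rho+1=0$, it follows that
$\partial_{a_0}\xi_\rho\varpi=\partial_{a_\rho}(-\varpi+\varpi)=0$. So we
may compute $\xi_\rho\varpi$ by letting $a_0\to\infty$. In this limit
$a_0\Pi\to1$, $t_{\rho'}\to s_{\rho'}$ for $\rho'\ne0$, and the leading
term of $\xi_\rho$ is $a_0\partial_{a_\rho}$. We find
\begin{equation}\label{roots}
 \xi_\rho\Pi=0,\qquad
 \Pi\,dt_\beta(\xi_\rho)=\sum_{\rho'\in G^\circ}\beta_{\rho'}\,
 \frac{\partial s_{\rho'}}{\partial a_\rho}.
\end{equation}

As $\beta$ runs over a basis of $\Lambda_\nabla$, the $|\A|-5$ covectors
$\Pi\,dt_\beta$ form a basis of $T^*$. Their product takes the value
$\Pi^{|\A|-5}\det(\partial t/\partial a)$ on $\sigma_{\log}$. By
\eqref{roots}, those $\beta$ which vanish at the interior points of the
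facets give a basis of the dual of $H^{2,1}_\pol$, as asserted in
\S\ref{sec:sides}. The others pair with the $\xi_\rho$ with determinant
$\prod_{\dim G=3}J_G$. By \eqref{sigmam}, each facet therefore contributes
$J_G^{-1}$, and $l_G=1$ for a facet.

Collecting all factors and using $\Xi=\Pi\eta_0$, we obtain
\[
 \sigma=\Pi^{|\A|-2}\det\Bigl(\frac{\partial t}{\partial a}\Bigr)
 \prod_{G\ne\nabla}J_G^{(-1)^{\dim G}l_G}\prod_\rho a_\rho^{-k_\rho}
 \cdot\eta_0^3\otimes\eta_1 .
\]
Substitute this into Lemma \ref{torsion}, and use $\chi(Y)=-\chi(X)$.
\end{proof}

\section{The proof of the main result}\label{sec:proof}

Put $\Phi=F_1(t(a))+\frac12\log\Theta(a)$. It is the sum of an affine
linear form in the $\log a_\rho$ and a formal power series in the
$a^\beta$. By Proposition \ref{B}, Theorem \ref{main} will follow once we
show that $\Phi$ is constant.

By Proposition \ref{positive}, the power series contains no monomial with
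$\beta_0\ne0$. So $\Phi$ does not change if we drop these monomials from
each of its terms. This has the following effects:
\begin{gather*}
 \Pi\to a_0^{-1},\qquad t_0\to\log a_0,\qquad
 t_\rho\to s_\rho\quad(\rho\ne0),\\
 \det\frac{\partial t}{\partial a}\to a_0^{-1}\prod_{G\ne\nabla}J_G,\qquad
 E_\nabla\to a_0^{\Vol(\nabla)}\prod_{\dim G=3}E_G .
\end{gather*}
The last one is (E1). The factors belonging to the facets cancel. Up to a
power of $a_0$, the function $\Theta$ becomes
\[
 \Theta_0=\prod_{\dim G\le2}E_G^{(-1)^{\dim G}v_G/6}\,
 J_G^{1+(-1)^{\dim G}l_G}.
\]
The series $F_1$ becomes its linear term plus
$\sum_{\beta_0=0}N_\beta q^\beta$. We now expand in the variables $s_\rho$,
and treat the linear terms and the power series separately.

\subsection{The linear terms}
Let $\rho\ne0$ lie in the relative interior of a face $G_\rho$, and put
$D=X\cap D_\rho$. If $G_\rho$ is a facet, then $D$ is empty and $a_\rho$
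does not occur in $\Theta_0$. Assume that $\dim G_\rho\le2$.

For a face $G$ of dimension at most two, let $n_G(\rho)$ be the number of
maximal simplices of $G$ containing $\rho$. These simplices are unimodular.
By (E1), the exponent of $a_\rho$ in the leading monomial of $\Theta_0$ is
\[
 \frac16\sum_{\dim G\le2}(-1)^{\dim G}v_G\,n_G(\rho)
 -\bigl(1+(-1)^{\dim G_\rho}l_{G_\rho}\bigr).
\]
By the description of the strata of $X$ in \S\ref{sec:prelim}, the sum is
$\chi(D)$. The expression in parentheses is $\chi(\OO_D)$. Adjunction and
Noether's formula give
\[
 \frac16\chi(D)-\chi(\OO_D)=\frac1{12}\int_Xc_2(X)D_\rho .
\]
So the coefficient of $s_\rho$ in $\Phi$ is zero.

Finally, $F_1$ is invariant under a common rescaling of the $a_\rho$. So is
$|\Theta|$, by Proposition \ref{B}, since $Y_a$, $\eta_0$ and $\eta_1$ are
invariant. Hence the coefficient of $\log a_0$ vanishes too.

\subsection{The power series}
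For a two-dimensional face we have $1+l_G=v_G$. The vertices contribute
nothing to the brackets. Using \eqref{small}, we get
\[
 -\frac12[\log\Theta_0]=\sum_{\dim G=2}v_G
 \Bigl[-\frac1{12}\log E_G-\frac12\log J_G\Bigr]
 +\sum_e\Bigl(\frac{v_e}{12}+\frac{1-l_e}4\Bigr)[\log\delta_e].
\]
By Proposition \ref{polygon}, the first sum equals
\[
 \sum_{\dim G=2}v_G\sum_{0\ne\beta\in\Lambda_G}N^G_\beta q^\beta
 -\sum_e\frac{p_e}6[\log\delta_e].
\]
By \eqref{pick}, the total coefficient of $[\log\delta_e]$ is
$-(l_e-1+p_e)/12$. With \eqref{nbeta}, this gives
\[
 -\frac12[\log\Theta_0]=
 \sum_{\dim G=2}v_G\sum_{0\ne\beta\in\Lambda_G}N^G_\beta q^\beta
 +\sum_e(2l_e-2+2p_e)\sum_{0\ne\beta\in\Lambda_e}n_\beta q^\beta .
\]
By Proposition \ref{gluing}, the right hand side is
$\sum_{\beta_0=0}N_\beta q^\beta$.

Thus $\Phi$ is constant. This is the first statement of Theorem \ref{main}.
It implies that $F_1$ converges, because $\log\Theta$ does and the mirror
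map is invertible. The second statement now follows from Proposition
\ref{B}. \qed

\end{document}
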